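\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\VV{\mathbb{V}}
\def\GG{\mathbb{G}}
\def\calE{\mathcal{E}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calW{\mathcal{W}}
\def\frakg{\mathfrak{g}}
\def\frakh{\mathfrak{h}}
\def\so{\mathfrak{so}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[K3 surfaces and non-abelian Shimura varieties]{Cyclic covers of K3 surfaces\\ and Shimura varieties of non-abelian type}
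\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 14G35, 14J28.}
\keywords{period map; Mumford--Tate domain; Shimura variety; elliptic K3 surface}
\begin{abstract}
We attach cyclic covers to elliptic K3 surfaces, and use their cohomology to construct period maps with Zariski dense monodromy to Shimura varieties of mixed type $D_n$.
These Shimura varieties are not of abelian type.
We obtain infinitely many of them in which the Hodge generic points of geometric origin are dense.
We also show that the moduli space of elliptic K3 surfaces gives in this way a subvariety of dimension $18$ in a Shimura variety of type $D_{22}$.
\end{abstract}
\maketitle

\section{Introduction}
A Shimura variety parametrizes Hodge structures, and Deligne \cite{D2} expressed the hope that they always come from algebraic geometry.
This is known when they can be built from abelian varieties.
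The purpose of this paper is to realize, in the cohomology of explicit surfaces, Hodge generic points of Shimura varieties for which no such construction exists.
The surfaces are obtained from elliptic K3 surfaces by extracting a root of one rational function.

\subsection{Period domains and Siegel spaces}
We call a rational Hodge structure \emph{geometric} if it is a direct summand of a sum of structures $H^i(Z,\QQ)(j)$ with $Z$ smooth and projective.
We call it \emph{abelian} if the $Z$ can be taken to be abelian varieties.

A basic way to study a period domain is to compare it with a Siegel space.
For odd weight Hayama \cite{H} does this through the Weil intermediate Jacobian, extends the comparison to some boundary components of Kato and Usui \cite{KU}, and proposes Mumford--Tate domains as a further setting.
His map is in general only real analytic.
For a Hodge structure to be abelian there is a strong necessary condition, due to Deligne \cite[\S 7]{D1}: the Lie algebra of its Mumford--Tate group must have Hodge types in
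\begin{equation}\label{types}
\{(-1,1),\ (0,0),\ (1,-1)\}.
\end{equation}
Under this condition the arithmetic quotients of the Mumford--Tate domain by congruence groups are connected Shimura varieties.
We will see that \eqref{types} is not sufficient, even for summands of the second cohomology of surfaces.

\subsection{Shimura varieties of mixed type}
Let $(G,X)$ be a Shimura datum with $G$ adjoint and $\QQ$-simple, and put $\frakg=\Lie G$.
Each $h\in X$ defines a Hodge structure on $\frakg$.
These form a variation $\GG$ on the connected Shimura variety $\Gamma\backslash X^+$.
The point $h$ is \emph{Hodge generic} if its Mumford--Tate group is $G$.

By Satake \cite{Sat} and Deligne \cite[\S 2.3]{D2}, the Hodge structure at such a point is abelian except for the types $E_6$, $E_7$ and certain data of type $D_n$.
For $n\geq 5$ the excluded data are those for which $\frakg_{\RR}$ has both a factor $\so(2,2n-2)$ and a factor $\so^*(2n)$.
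They are said to be of \emph{mixed type} $D_n$; the word does not refer to mixed Hodge structures.

Milne \cite{M1} realized the Shimura varieties of abelian type with rational weight as moduli of motives.
For the excluded types it is not known whether there is any such interpretation \cite[Introduction]{M2}.
Several of its expected consequences have been proved without motives, for example by Klevdal and Patrikis \cite{KP} and by Bakker, Shankar and Tsimerman \cite{BST}.
The CM points, and more generally the special subvarieties of abelian type, carry geometric Hodge structures, but none of their points is Hodge generic.
As far as we know, no Hodge generic point of a Shimura variety of mixed type was known to be geometric.

\subsection{Cyclic covers of K3 surfaces}
Let $y^2=f(x,t)$ be an elliptic K3 surface, where $f$ is a monic cubic in $x$ with discriminant $\Delta(t)$.
We consider a smooth projective model $\bar Y$ of the surface
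\begin{equation}\label{surface}
y^2=f(x,t),\qquad u^N=\Delta(t)/y^4 .
\end{equation}
Our main result is the following.

\begin{thm}\label{main1}
Let $(N,n,a)$ be one of the following:
\begin{itemize}
\item[(I)] $N=14$, $5\leq n\leq 22$ and $a=1$;
\item[(II)] $N\geq 7$ is any prime, $5\leq n\leq 10$ and $a=\lfloor N/6\rfloor$.
\end{itemize}
Put $F=\QQ(\cos (2\pi/N))$.
There is a Shimura datum $(G,X)$ of mixed type $D_n$ with
$$G=\Res_{F/\QQ}G_0,\qquad \frakg_{\RR}\cong\so(2,2n-2)^{a}\oplus\so^*(2n)^{[F:\QQ]-a},$$
a smooth projective family of surfaces $\bar Y_s$ as in \eqref{surface} over a smooth connected variety $S'$, and a morphism $\Phi:S'\to\Gamma\backslash X^+$, such that:
\begin{enumerate}
\item the image of $\pi_1(S')$ is Zariski dense in $G$;
\item $\Phi^*\GG$ is a direct summand of the variation $H^4(\bar Y_s\times\bar Y_s,\QQ)(2)$.
\end{enumerate}
In particular the Hodge generic points whose Hodge structure is geometric are dense in $X$.
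None of these Hodge structures is abelian.
\end{thm}

The canonical model of $\Gamma\backslash X^+$ carries $\ell$-adic local systems $\GG_\ell$, and their fibres at algebraic points are Galois representations.
These are realized by the same surfaces.

\begin{thm}\label{main2}
The family and the map $\Phi$ are defined over a number field $k$.
For every prime $\ell$, the sheaf $\Phi^*\GG_\ell$ on $S'_k$ is a direct summand of the sheaf with fibres $H^4_{\text{\'et}}(\bar Y_s\times\bar Y_s,\QQ_\ell(2))$.
For a Zariski dense set of closed points $s$, the image of the Galois representation at $\Phi(s)$ is Zariski dense in $G_{\QQ_\ell}$.
\end{thm}

The idea is as follows.
The fibres of \eqref{surface} over the $t$-line give two-dimensional representations of $SL_2(\ZZ)$ which are Galois conjugate to each other.
Some are unitary, and the others carry nontrivial variations of weight one.
We take their cohomology on the $t$-line.
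A unitary one gives an orthogonal space with two Hodge types, and hence a factor $\so^*(2n)$.
For the others we show that there is exactly one holomorphic $2$-form, as on the K3 surface itself, and this gives a factor $\so(2,2n-2)$.

\subsection{The (1,42,1)-case and the (1,18,1)-case}
The largest values of $n$ come from two complete moduli spaces.
For $n=22$ in (I) we use all elliptic K3 surfaces with a section.
For $n=10$ in (II) we use all those whose $2$-torsion points are rational.

\begin{prop}\label{main3}
In these cases the image of $\Phi$ has dimension $18$ and $6$ respectively.
Thus the period map is generically finite on the moduli space.
\end{prop}

\subsection{Further problems}
We do not prove that $\GG$ is geometric on the whole Shimura variety.
For $n=22$ that variety has dimension $504$, so Deligne's problem in its full form remains open.
We also have no examples with $n>22$, and we do not treat the types $D_4$, $E_6$ and $E_7$.
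It would be interesting to know whether our monodromy groups are arithmetic, and to describe the boundary points reached by our families (see Remark \ref{boundary}).

\section{R-type and H-type eigenspaces}
We fix a positive integer $N$ which does not divide $12$, and put $A=(\ZZ/N)^\times$.
We write $|x|_{\ZZ}$ for the distance from $x\in\RR$ to the nearest integer.

\subsection{Cyclic covers of elliptic curves}
Let $y^2=f(x)$ be an elliptic curve, with $f$ a monic cubic of discriminant $\Delta$.
The function $\Delta/y^4$ is invariant under the coordinate changes $(x,y)\mapsto(\lambda^2x+c,\lambda^3y)$.
Hence the possibly disconnected curve
$$C:\quad y^2=f(x),\quad u^N=\Delta/f(x)^2,\quad f(x)\neq 0$$
depends functorially on the elliptic curve.
It is an \'etale cover of $\{f\neq0\}$ with group $\{\pm1\}\times\mu_N$.
For $r\in A$ let $W_r\subset H^1(C,\CC)$ be the eigenspace for the character by which this group acts on $u^r/y$.

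The space $W_r$ is the cohomology of a rank one local system on $\PP^1$ minus four points.
All four local monodromies are nontrivial because $N\nmid 12$.
Therefore $\dim W_r=2$, the eigenspace is the same with or without compact supports, and the character occurs in no other degree (\cite[\S 2]{DM}).
By functoriality $W_r$ is a local system on the moduli stack $\calM_{1,1}$, that is, a representation of $SL_2(\ZZ)$.
The element $-1$ acts by $y\mapsto -y$, so it acts on $W_r$ by $-1$.

These are classical hypergeometric local systems.
Up to a character they are Burau representations of the braid group on three strands; see \cite{DM}, \cite{CW} and \cite{Mc} for their Hodge theory and their Galois conjugates.
We prove the facts that we need.
Put $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\begin{lem}\label{W}
\begin{enumerate}
\item The eigenvalues of $T$ on $W_r$ are $e^{\pm2\pi ir/N}$.
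\item $\det W_r$ is trivial, and $\overline{W_r}=W_{-r}\cong W_r$ as representations.
\item $W_r$ is irreducible under the principal congruence subgroup $\Gamma(2)$.
\item No torsion element $\neq1$ of $SL_2(\ZZ)$ has the eigenvalue $1$ on $W_r$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $f=(x^2-t)(x-1)$ with $t$ small, and put $\nu=r/N$.
Consider the regularized periods of $\Delta^{\nu}f^{-1/2-2\nu}dx$ along $[-\sqrt t,\sqrt t]$ and $[1,\infty]$.
They are $t^{-\nu}$ and $t^{\nu}$ times holomorphic functions of $t$.
The values of these functions at $0$ are nonzero multiples of the beta values
$$B(\tfrac12,\tfrac12-2\nu),\qquad B(\tfrac12+6\nu,\tfrac12-2\nu),$$
which are finite and nonzero since $12\nu\notin\ZZ$.

(2) The conjugates of $T$ generate $SL_2(\ZZ)$, so the determinant is trivial and $W_r$ is self-dual.
The cup product makes $W_{-r}$ dual to $W_r$.

(3) The eigenvalues of $T^2\in\Gamma(2)$ are distinct.
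A line stable under $\Gamma(2)$ is therefore stable under all conjugates of $T$, and defines a character of $SL_2(\ZZ)$.
Every such character has order dividing $12$, which contradicts (1).

(4) Such an element would act trivially by (2).
Its order cannot be even, since $-1$ would be one of its powers.
If its order is $3$, the quotient of $SL_2(\ZZ)$ by its normal closure is cyclic, which contradicts (3).
\end{proof}

\begin{dfn}
We call $r\in A$ \emph{R-type} if $|2r/N|_{\ZZ}<1/6$, and \emph{H-type} otherwise.
\end{dfn}

Let $\kappa=\kappa(r)$ be the number with $\kappa\equiv r/N \pmod{\frac12\ZZ}$ and $|\kappa|<1/4$.
Then $\kappa\neq0,\pm1/12$, and $r$ is R-type if and only if $|\kappa|<1/12$.
The form
$$\eta=\Delta^{\kappa}f^{-1/2-2\kappa}dx$$
is a constant multiple of $u^rdx/y$ times an integral power of $f$.
We write $\|\eta\|^2=\int|\eta\wedge\bar\eta|$.

\begin{lem}\label{curve}
If $r$ is H-type, then $W_r$ has a single Hodge type, and so is unitary.
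If $r$ is R-type, then $W_r^{1,0}=\CC\eta$ and
\begin{equation}\label{norm}
\|\eta\|^2\asymp R^{-1}(R/\rho)^{4|\kappa|}.
\end{equation}
Here $R$ and $\rho$ are the largest and the smallest distance between two roots of $f$, and the implied constants depend only on $N$.
\end{lem}
\begin{proof}
The space $W_r^{1,0}$ consists of the square integrable forms $Q(x)\eta$ with $Q$ rational.
Since $0<\frac12+2\kappa<1$, integrability at finite points means that $Q$ is a polynomial.
At infinity it means that $\deg Q<\frac12+6\kappa$.
Hence $\dim W_r^{1,0}$ is $0$, $1$ or $2$ according as $\kappa<-1/12$, $|\kappa|<1/12$ or $\kappa>1/12$.

Both sides of \eqref{norm} are homogeneous of degree $-1$ in the roots, so we may assume $R=1$.
By compactness we may also assume that $\rho$ is small.
Then $|\Delta|^{2\kappa}\asymp\rho^{4\kappa}$.
Let $e$ be one of the two close roots.
The integral of $|f|^{-1-4\kappa}$ is $\asymp\rho^{-8\kappa}$ on $|x-e|\leq2\rho$, and is $\asymp1$ on $|x-e|\geq1/4$.
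On the annulus between them it is
$$\asymp\int_{2\rho}^{1/4}z^{-1-8\kappa}\,dz=O(\max(1,\rho^{-8\kappa})),$$
because $\kappa\neq0$.
Thus $\|\eta\|^2\asymp\rho^{4\kappa}\max(1,\rho^{-8\kappa})=\rho^{-4|\kappa|}$.
\end{proof}

\subsection{Cyclic covers of elliptic K3 surfaces}
Consider an elliptic K3 surface with minimal Weierstrass equation
$$y^2=f=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in H^0(\PP^1,\calO(2i)).$$
Let $\Sigma=\{\Delta=0\}$ and $U=\PP^1-\Sigma$, and write $|\Sigma|=n+2$.

\begin{dfn}
We call the surface \emph{admissible} if the following hold:
\begin{itemize}
\item[(a)] every fibre of type $I_m$ or $I_m^*$ with $m\geq1$ has $m\leq6$ and $N\nmid2m$;
\item[(b)] either $\Delta$ is a square, or $|r/N|_{\ZZ}<1/12$ for every R-type $r$.
\end{itemize}
\end{dfn}

Let $Y\to U$ be the family of the curves $C$, and let $\bar Y$ be a smooth projective compactification of $Y$.
Let $V_r\subset H^2(Y,\CC)$ be the eigenspace of the character of $u^r/y$.
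There is a subspace $V\subset H^2(Y,\QQ)$ with
$$V_{\CC}=\bigoplus_{r\in A}V_r,$$
and $\Aut(\CC)$ permutes the $V_r$ transitively through its action on $\mu_N$.

\begin{prop}\label{hodge}
For an admissible surface, $V$ is a direct summand of the Hodge structure $H^2(\bar Y,\QQ)$.
Each $V_r$ has dimension $2n$ and carries a nondegenerate symmetric form.
Its Hodge numbers $(h^{2,0},h^{1,1},h^{0,2})$ are
$$(1,2n-2,1)\ \text{ if $r$ is R-type},\qquad (n,n,0)\text{ or }(0,n,n)\ \text{ if $r$ is H-type}.$$
\end{prop}
\begin{proof}
The Leray spectral sequence gives $V_r=H^1(U,W_r)$, and likewise with compact supports.
The monodromy at a singular fibre is conjugate to $\pm T^m$ with $m\geq1$, or is a torsion element $\neq1$.
By Lemma \ref{W} and (a), it does not have the eigenvalue $1$ on $W_r$.
Writing $\iota:U\to\PP^1$ for the inclusion, we get
\begin{equation}\label{clean}
H^1_c(U,W_r)=H^1(\PP^1,\iota_*W_r)=H^1(U,W_r).
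\end{equation}
This space has dimension $-2\chi(U)=2n$.
The cup product and the alternating form on $W_r$ give the symmetric form.
Since $H^2_c(Y)\to H^2(Y)$ factors through $H^2(\bar Y)$, the first assertion follows from \eqref{clean}.
In particular $V_r^{2,0}$ is the space of square integrable holomorphic $2$-forms on $Y$ with the given character.
By Fubini's theorem it is the space of square integrable holomorphic $1$-forms on $U$ with values in the Hodge bundle $\calW_r^{1,0}$.

Let $r$ be H-type.
Replacing $r$ by $-r$, we may assume that $W_r$ has type $(1,0)$.
Then $\calW_{-r}^{1,0}=0$, so $h^{0,2}(V_r)=h^{2,0}(V_{-r})=0$.
For the unitary local system $W_r$ there is the Hodge decomposition (\cite{Zu})
$$H^1(\PP^1,\iota_*W_r)=H^{1,0}(W_r)\oplus\overline{H^{1,0}(\overline{W_r})},$$
where $H^{1,0}$ denotes square integrable holomorphic $1$-forms.
Since $\overline{W_r}\cong W_r$, both summands have dimension $n$.
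Hence $h^{2,0}(V_r)=n$.

Let $r$ be R-type.
By (b), $\eta$ is a single-valued relative form on $Y$ with the given character.
Indeed it is $u^rdx/y$ times an integral power of $\Delta/f^2$, or of $\sqrt\Delta/f$ when $\Delta$ is a square.
It transforms like $dx/y$ under changes of Weierstrass coordinates.
An element of $V_r^{2,0}$ extends to $\bar Y$, so it has the form $\phi\,\eta\wedge dt$ with $\phi$ a rational function on $\PP^1$.

We test integrability at a point of $\PP^1$, using a local coordinate $t$ and a local minimal equation.
Let $m\geq0$ be the order of the pole of the $j$-invariant.
Then $R\asymp|t|^c$ and $\rho/R\asymp|t|^{m/2}$, where
$$c=0\ \text{ for }I_m,\qquad c=1\ \text{ for }I_m^*,\qquad c=\tfrac16\ord\Delta\leq\tfrac53\ \text{ for the other types}.$$
By \eqref{norm} we have $\|\eta\|^2\asymp|t|^{-c-2m|\kappa|}$.
Condition (a) and $|\kappa|<1/12$ give $0\leq c+2m|\kappa|<2$.
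So the form is square integrable near this fibre if and only if $\phi$ is regular at the point.
This is also the condition for $\phi\,dx\wedge dt/y$ to be holomorphic on the K3 surface.
Therefore $h^{2,0}(V_r)=1$.
As $-r$ is R-type as well, $h^{0,2}(V_r)=1$.
\end{proof}

\subsection{Monodromy and Mumford--Tate groups}
Consider a family of admissible surfaces over a smooth connected quasi-projective variety $S$, with $\Sigma$ finite \'etale over $S$ and with $n\geq5$.
We get local systems $\VV$ and $\VV_r$ on $S$.
The symmetric form on $\VV_r$ is flat, because $\det W_r$ is trivial on $\calM_{1,1}$.
Shrinking $S$ does not change the monodromy group, so we may assume that the $\bar Y$ form a smooth projective family.
Then $\VV$ is a direct summand of its second cohomology.

Fix a very general point of $S$.
Let $M$ be the Mumford--Tate group of $V$, and let $H$ be the identity component of the Zariski closure of the monodromy group.
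We use two standard facts.
\begin{itemize}
\item $H$ is a normal subgroup of $M^{\mathrm{der}}$, and $M$ contains the Mumford--Tate groups of all the fibres after parallel transport (\cite[\S 7]{D1}, \cite{A}).
\item A global flat section of a polarizable variation on a smooth quasi-projective variety which has type $(0,0)$ at one point has type $(0,0)$ everywhere (the theorem of the fixed part, \cite[\S 7]{Sc}).
\end{itemize}
The next lemma is a variant of Zarhin's theorem on Hodge groups of K3 surfaces \cite{Za}.

\begin{lem}\label{big}
Assume that $\VV_r$ is irreducible for some R-type $r$.
Then $H_{\CC}$ maps onto $SO(V_{r'})$ for every $r'\in A$.
\end{lem}
\begin{proof}
Since $H$ is defined over $\QQ$, it suffices to treat $r'=r$.
Let $\frakh_r\subset\so(V_r)$ be the image of $\Lie H_{\CC}$.
It is semisimple.
At every point of $S$ the Hodge cocharacter normalizes $\frakh_r$, and so preserves each isotypic component of $V_r$.
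Exactly one component contains the line $V_r^{2,0}$, and these components form a sub-local system.
Hence $V_r$ is isotypic, say $V_r=L\otimes L'$ with $L$ irreducible and $L'$ trivial under $\frakh_r$.

Let $\delta$ be the operator which is multiplication by $p$ on $V_r^{p,2-p}$.
Derivations of $\frakh_r$ are inner, so $\delta=Z\otimes1+1\otimes Z'$ with $Z\in\frakh_r$, and both $Z$ and $Z'$ are semisimple.
Suppose $Z=0$.
Then the projector onto $V_r^{2,0}$ commutes with $H$, and extends to a flat section on a finite \'etale cover of $S$.
By the theorem of the fixed part its image is $V_r^{2,0}$ at every point.
This contradicts irreducibility, so $Z\neq0$.

Counting the eigenvalues of $Z$ and $Z'$ gives a factorization
$$1+(2n-2)z+z^2=P_L(z)P_{L'}(z)$$
into polynomials with nonnegative integer coefficients, with $P_L$ nonconstant.
The left side is irreducible over $\ZZ$.
Therefore $\dim L'=1$ and $V_r$ is irreducible under $\frakh_r$.
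As $Z$ has trace zero, $Z=\delta-1$.

Now $Z$ defines a grading $\so(V_r)=\so^{-1}\oplus\so^0\oplus\so^1$, with $\so^{-1}\cong\Hom(V_r^{2,0},V_r^{1,1})$, and $\frakh_r$ is a graded subalgebra.
The line $V_r^{2,0}$ generates $V_r$ and is stable under $\frakh_r^0\oplus\frakh_r^1$.
Hence $V_r^{1,1}=\frakh_r^{-1}V_r^{2,0}$, that is, $\frakh_r^{-1}=\so^{-1}$.
In the same way $\frakh_r^{1}=\so^{1}$.
These two spaces generate $\so(V_r)$.
\end{proof}

\begin{thm}\label{datum}
Assume that both types occur in $A$, and that $\VV_r$ is irreducible for some R-type $r$.
Then $M^{\mathrm{der}}=H$.
The group $G=M^{\mathrm{ad}}$, with the conjugacy class $X$ of the Hodge structure, is a Shimura datum of mixed type $D_n$.

Assume moreover that
\begin{equation}\label{stab}
\text{only $\pm1\in A$ preserve the set of R-type elements under multiplication.}
\end{equation}
Then $G=\Res_{F/\QQ}G_0$ with $F=\QQ(\cos(2\pi/N))$, and
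$$\frakg_{\RR}\cong\so(2,2n-2)^a\oplus\so^*(2n)^b,$$
where $2a$ and $2b$ are the numbers of R-type and H-type elements.
\end{thm}
\begin{proof}
The group $M$ is reductive and preserves each $V_r$.
A normal complement of $H$ in $M^{\mathrm{der}}$ acts by scalars on each $V_r$ by Lemma \ref{big}.
It is therefore trivial, and $\frakg=\Lie H$.

For each $r$, exactly one simple ideal $\frakg_r$ of $\frakg_{\CC}$ acts nontrivially on $V_r$, and $\frakg_r\cong\so(V_r)$.
The map $r\mapsto\frakg_r$ is Galois equivariant, and every simple ideal occurs.
So $G$ is $\QQ$-simple of type $D_n$.

By Proposition \ref{hodge}, the element $Z_r\in\frakg_r$ which gives the Hodge grading has on $V_r$ the eigenvalues
\begin{equation}\label{Z}
(1,0,\dots,0,-1)\quad\text{or}\quad(\tfrac12,\dots,\tfrac12,-\tfrac12,\dots,-\tfrac12),
\end{equation}
according as $r$ is R-type or H-type.
In both cases its eigenvalues on $\frakg_r\cong\wedge^2V_r$ are $1,0,-1$.
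Thus \eqref{types} holds and the Hodge structure is nontrivial on every factor.
The Weil operator gives a Cartan involution, since $V$ is polarizable.
Hence $(G,X)$ is a Shimura datum.

This Cartan involution is inner, so each $\frakg_r$ is defined over $\RR$.
Its part of degree $0$ is the complexification of a maximal compact subalgebra.
This part is $\so_2\oplus\so_{2n-2}$ for R-type and $\mathfrak{gl}_n$ for H-type.
The real forms are therefore $\so(2,2n-2)$ and $\so^*(2n)$.

Finally, the fibres of $r\mapsto\frakg_r$ are the cosets of a subgroup of $A$ containing $-1$.
This subgroup preserves the types, because the two real forms are not isomorphic for $n\geq5$.
Under \eqref{stab} the Galois set of simple ideals is thus $A/\{\pm1\}=\Hom(F,\CC)$.
This proves the last assertion.
\end{proof}

\begin{rem}\label{nonab}
We recall from \cite{Sat} and \cite{D2} why $\frakg$ is not abelian at a Hodge generic point.
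Otherwise $\frakg$ would be an ideal in the Mumford--Tate Lie algebra of an abelian variety $B$.
On an irreducible $\frakg_r$-constituent of $H^1(B,\CC)$, the eigenvalues of $Z_r$ would differ by at most $1$.
For R-type $r$ this forces a nontrivial constituent to be a half-spin representation.
By Galois conjugation a half-spin representation would also occur for H-type $r$.
But there the extreme eigenvalues of $Z_r$ differ by at least $\lfloor(n-1)/2\rfloor\geq2$, by \eqref{Z}.
\end{rem}

\subsection{Maps to the Shimura varieties}
We keep the first assumptions of Theorem \ref{datum}.
Let $\Gamma\backslash X^+$ be a connected component of the Shimura variety of $(G,X)$ at a neat level, where $X^+$ contains the Hodge structure of our base point.
The monodromy of $\VV$ preserves a lattice.
So there is a connected finite \'etale cover $S'\to S$ whose monodromy lies in $H(\QQ)$ and maps into $\Gamma$.
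We obtain the period map
$$\Phi:S'\to\Gamma\backslash X^+,$$
which is algebraic by Borel \cite{Bo}.

\begin{cor}\label{map}
The image of $\pi_1(S')$ is Zariski dense in $G$, and $\Phi^*\GG$ is a direct summand of the variation $H^4(\bar Y_s\times\bar Y_s,\QQ)(2)$.
The Hodge generic points with geometric Hodge structure are dense in $X$.
\end{cor}
\begin{proof}
The first assertion holds because $H=M^{\mathrm{der}}$.
The variation $\Phi^*\GG$ is the subvariation $\Lie H$ of $\End(\VV)\cong\VV\otimes\VV(2)$.
It is a direct summand, since the trace form is nondegenerate on it.
The K\"unneth formula gives the second assertion.

Our base point gives a Hodge generic $h\in X$ with geometric Hodge structure.
All points of the orbit $G(\QQ)h$ have isomorphic Hodge structures, and this orbit is dense by real approximation.
\end{proof}

\begin{prop}\label{galois}
If the family is defined over $\bar\QQ$, then the conclusions of Theorem \ref{main2} hold for $\Phi$.
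\end{prop}
\begin{proof}
Both $S'$ and $\Gamma\backslash X^+$ are defined over $\bar\QQ$.
Spread $\Phi$ out to a $\bar\QQ$-morphism $S'\times B\to\Gamma\backslash X^+$, where $B$ is a smooth connected variety.
The image of $\pi_1(B)$ centralizes a Zariski dense subgroup of the adjoint group $G$, so it is trivial.
The restriction to $\{s\}\times B$ then lifts to the bounded domain $X^+$, and is constant.
Hence $\Phi$ is defined over a number field $k$, which we choose so that the family and its group action are defined over $k$ too.

Let $\VV_\ell$ be the $\ell$-adic version of $\VV$ on $S'_k$.
By \eqref{clean} it is a direct summand of the second cohomology of the family $\bar Y$, and its dual is $\VV_\ell(2)$.
The subspace $\frakg_{\QQ_\ell}\subset\End(V_{\QQ_\ell})$ is the Lie algebra of the Zariski closure of the geometric monodromy.
It is therefore stable under $\pi_1(S'_k)$, and it is a direct summand by the trace form.

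This action and the action on $\Phi^*\GG_\ell$ are two homomorphisms $\pi_1(S'_k)\to\Aut(\frakg_{\QQ_\ell})$, where $\Aut$ refers to the Lie algebra structure.
They agree on the normal subgroup $\pi_1(S'_{\bar k})$.
The image of this subgroup is Zariski dense in $G$, so its centralizer in $\Aut(\frakg_{\QQ_\ell})$ is trivial.
Hence the two homomorphisms are equal.

By Serre's form of Hilbert's irreducibility theorem \cite[\S 10.6]{Se}, there is a Zariski dense set of closed points at which the Galois image is open in the image of $\pi_1(S'_k)$.
At these points it is Zariski dense in $G_{\QQ_\ell}$.
\end{proof}

\begin{rem}\label{boundary}
An H-type eigenspace has only two Hodge types.
By the monodromy theorem, the logarithm of a unipotent local monodromy has square zero on it.
By Galois conjugation the same holds on all of $V$.
Thus every degeneration of $\VV$ satisfies the square-zero condition considered for odd weight in \cite{H}, even when the K3 surfaces degenerate maximally.
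\end{rem}

\section{The linear families}
In this section we construct families which satisfy the assumptions of Theorem \ref{datum}.
They are of two types:
\begin{itemize}
\item[(I)] $N=14$ and $f=x^3+\alpha x+\beta$, with $(\deg\alpha,\deg\beta)=(8,12)$;
\item[(II)] $N\geq7$ is prime and $f=x(x-\alpha)(x-\beta)$, with $(\deg\alpha,\deg\beta)=(4,4)$.
\end{itemize}
Here $\alpha$ and $\beta$ are binary forms, which we require to vanish to at least given orders at $0$ and $\infty$.
The pairs $(\alpha,\beta)$ then form the vector space
$$P=H^0(\PP^1,\calE),\qquad \calE=\calO(d_1)\oplus\calO(d_2),$$
where $d_1,d_2$ are the degrees minus the required orders.
We will always have $d_1,d_2\geq1$.
Let $S\subset P$ be the dense open set where the singular fibres are those of the general member.

\subsection{Preliminary}
We first prove irreducibility.
The use of the Fourier transform on a linear space of parameters follows Katz and Laumon \cite{KL} and Katz \cite{K}.

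\begin{lem}\label{fourier}
Let $W$ be an irreducible local system on a dense open subset of the total space of $\calE$, where $d_1,d_2\geq1$.
On a dense open subset of $P$, consider the local system with fibres $H^1(\PP^1,\iota_*s^*W)$, where $\iota$ is the inclusion of the domain of $s^*W$.
It has at most one nontrivial composition factor, counted with multiplicity.
\end{lem}
\begin{proof}
Let $\mathcal{K}$ be the simple regular holonomic $\mathcal{D}$-module on $\calE$ which extends $W$.
Let $e:\PP^1\times P\to\calE$ be the evaluation map and $p:\PP^1\times P\to P$ the projection.
The map $e$ is a surjection of vector bundles, so $e^*\mathcal{K}$ is the minimal extension of $e^*W$.
By proper base change, our local system is the generic part of a cohomology module of $\mathcal{N}=p_+e^*\mathcal{K}$.

The Fourier transform of $\mathcal{D}$-modules on a vector bundle is an exact equivalence.
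It commutes with direct images along the base.
Up to shift, it changes the inverse image under a linear map into the direct image under the transposed map (\cite[\S 7]{KL}, \cite{BD}).
Hence, up to shift,
$$\widehat{\mathcal{N}}\cong q_+\widehat{\mathcal{K}},\qquad q:\calE^\vee\hookrightarrow\PP^1\times P^\vee\to P^\vee .$$
Since $d_1,d_2\geq1$, the map $q$ is a closed embedding over $P^\vee-\{0\}$; its image is the cone over a smooth rational normal scroll.
The module $\widehat{\mathcal{K}}$ is simple.
By Kashiwara's equivalence, the restriction of $\widehat{\mathcal{N}}$ to $P^\vee-\{0\}$ is zero or a single simple module.
All remaining composition factors are supported at the origin, and so are Fourier transforms of $\calO_P$.
\end{proof}

\begin{cor}\label{irr}
If the members of $S$ are admissible, then every $\VV_r$ is irreducible.
\end{cor}
\begin{proof}
Pull $W_r$ back to the open subset of $\calE$ where $t\neq0,\infty$ and $\Delta\neq0$.
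On one fibre of this subset over $\PP^1$, the monodromy group of the elliptic curve is $SL_2(\ZZ)$ for type-I and $\Gamma(2)$ for type-II.
So the pullback is irreducible by Lemma \ref{W}.
By Lemma \ref{fourier} and \eqref{clean}, $\VV_r$ has at most one nontrivial composition factor.

The set $S$ is stable under the action of $\lambda\in\CC^*$ by $(\lambda^2\alpha,\lambda^3\beta)$ for type-I, and by $(\lambda\alpha,\lambda\beta)$ for type-II.
This action twists the elliptic curve by $\sqrt\lambda$.
The loop $|\lambda|=1$ therefore acts by $-1$ on $W_r$, and hence on $V_r$.
So no composition factor is trivial.
\end{proof}

Next we compute the differential of the period map, as in the infinitesimal Torelli problem for elliptic surfaces \cite{Sai}.
For a tangent vector $v$ of $S$, let $\partial_v$ be the derivative in the direction $v$ with $t$ fixed.

\begin{lem}\label{diff}
Assume that the members of $S$ are admissible, that all their singular fibres have type $I_m$, and that $r$ is R-type.
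If the derivative of the Hodge filtration of $\VV_r$ vanishes along $v$, then $\partial_vj=\xi(j)$ for a global vector field $\xi$ on $\PP^1$.
\end{lem}
\begin{proof}
Let $\theta:\calW^{1,0}\to\calW^{0,1}\otimes\Omega^1(\log\Sigma)$ be the Higgs field of $W_r$ on $\PP^1\times S$, formed with the canonical extension.
Off $\Sigma$ it is pulled back from $\calM_{1,1}$, where it is nonzero because $W_r$ is irreducible.
Hence
$$\theta(\partial_v)/\theta(\partial_t)=\partial_vj/\partial_tj .$$

By \cite{Zu} the Hodge filtration of $V_r$ is computed by the logarithmic de Rham complex.
Since the restriction $\theta_t$ of $\theta$ to $\PP^1$ is injective, we have $V_r^{1,1}=H^0(\PP^1,\operatorname{coker}\theta_t)$.
The derivative $V_r^{2,0}\to V_r^{1,1}$ is the graded part of the connecting homomorphism which defines the Gauss--Manin connection \cite{KO}.
Over $U$ it therefore sends the generator $\eta\otimes dt$ to the class of $\pm\theta(\partial_v)\eta\otimes dt$.

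By the proof of Proposition \ref{hodge}, this generator has no zero on $U$.
So our assumption implies that the rational vector field $\xi=(\partial_vj/\partial_tj)\,\partial_t$ is regular on $U$.
At a point of $\Sigma$ the function $j$ has a pole whose order $m$ is constant in the family.
There $\partial_tj$ has a pole of order $m+1$, and $\partial_vj$ has a pole of order at most $m+1$.
Hence $\xi$ is regular everywhere.
\end{proof}

\subsection{Families for type-I}
For $N=14$ the R-type elements are $\pm1$, and the H-type elements are $\pm3,\pm5$.
So \eqref{stab} holds, and (b) holds because $1/14<1/12$.

At each of $0$ and $\infty$ we choose one column of the following table.
The second row is the fibre of the general member at that point.
$$
\begin{array}{c|cccccccc}
(\ord\alpha,\ord\beta)&(0,0)&(1,1)&(1,2)&(2,2)&(2,3)&(3,4)&(3,5)&(4,5)\\ \hline
\text{fibre}&I_0&II&III&IV&I_0^*&IV^*&III^*&II^*\\
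\epsilon&0&1&2&3&5&7&8&9
\end{array}
$$
For a singular fibre, $\epsilon=\ord\Delta-1$.
We exclude the choice of $II^*$ at both points, and then $d_1,d_2\geq1$.
By Bertini's theorem the other zeros of $\Delta$ are simple for the general member, and give fibres of type $I_1$.
Thus (a) holds.
Since $\deg\Delta=24$,
$$n=22-\epsilon_0-\epsilon_\infty .$$
The sums $\epsilon_0+\epsilon_\infty$ take every value from $0$ to $17$, so $n$ takes every value from $5$ to $22$.

\begin{proof}[Proof of Theorems \ref{main1}, \ref{main2} and Proposition \ref{main3} for type-I]
These families are defined over $\QQ$, and they satisfy the assumptions of Theorem \ref{datum} by Corollary \ref{irr}.
The two theorems follow from Theorem \ref{datum}, Remark \ref{nonab}, Corollary \ref{map} and Proposition \ref{galois}.

For $n=22$ we have $\dim P=22$, and all singular fibres have type $I_1$.
The function $j$ is a fractional linear function of $\alpha^3/\beta^2$.
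As $\alpha$ and $\beta$ are coprime, $\partial_vj=0$ holds only for $v\in\CC(2\alpha,3\beta)$.
The global vector fields on $\PP^1$ form a space of dimension $3$.
By Lemma \ref{diff}, the kernel of $d\Phi$ has dimension at most $4$.
On the other hand, the orbits of $GL_2(\CC)$ in $S$ have dimension $4$.
The surfaces in one orbit are isomorphic, so $\Phi$ is locally constant along it.
Hence $\Phi$ has rank $18$.
\end{proof}

\subsection{Families for type-II}
Here $\Delta=(\alpha\beta(\alpha-\beta))^2$ is a square, so (b) holds.
Put $a=\lfloor N/6\rfloor$.
An element $r$ is R-type if and only if $2r$ lies in
$$J=\{\pm1,\dots,\pm a\}\subset A .$$
Since $1\leq a<(N-1)/2$, both types occur.

We check \eqref{stab}.
If $gJ=J$, then $g\in J$, and we may assume $1\leq g\leq a$.
Suppose $g\geq2$, and let $cg$ be the least multiple of $g$ greater than $a$.
Then $1\leq c\leq a$ and $a<cg\leq2a<N-a$.
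So $c\in J$ and $cg\notin J$, which is a contradiction.

We use the following orders of vanishing.
$$
\begin{array}{c|cccc}
(\ord\alpha,\ord\beta)&(0,0)&(2,0)&(1,1)&(2,1)\\ \hline
\text{fibre}&I_0&I_4&I_0^*&I_2^*\\
\epsilon&0&1&2&3
\end{array}
$$
For a singular fibre, $\epsilon=\frac12\ord\Delta-1$.
We choose the columns at $0$ and $\infty$ so that
$$(\epsilon_0,\epsilon_\infty)=(0,0),\ (1,0),\ (2,0),\ (3,0),\ (2,2)\ \text{or}\ (3,2).$$
In each case $d_1,d_2\geq1$.
By Bertini's theorem the other zeros of $\alpha\beta(\alpha-\beta)$ are simple for the general member, and give fibres of type $I_2$.
Thus (a) holds, and
$$n=10-\epsilon_0-\epsilon_\infty$$
takes every value from $5$ to $10$.

\begin{proof}[Proof of Theorems \ref{main1}, \ref{main2} and Proposition \ref{main3} for type-II]
These families are also defined over $\QQ$ and satisfy the assumptions of Theorem \ref{datum} by Corollary \ref{irr}.
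The two theorems follow as for type-I.

For $n=10$ we have $\dim P=10$, and all singular fibres have type $I_2$.
Now $j$ is a nonconstant function of $\alpha/\beta$, so $\partial_vj=0$ holds only for $v\in\CC(\alpha,\beta)$.
Lemma \ref{diff} and the action of $GL_2(\CC)$ show again that the kernel of $d\Phi$ has dimension $4$.
Hence $\Phi$ has rank $6$.
\end{proof}

\end{document}
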